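\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\XX}{\mathfrak X}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\wdeg}{wdeg}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\pr}{pr}
\begin{document}
\title[Curve counting and Calabi--Yau metrics]{Curve counting and Calabi--Yau metrics via tropical curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine where the curves counted by Gromov--Witten invariants of the
plane and of K3 surfaces lie, when the degree and the genus are large.
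Choose the point constraints at random according to a volume form.
We show that all the curves through them, apart from an exponentially
small fraction, are close as currents to the K\"ahler form with that
volume form. In particular, the curves counted by the Bryan--Leung formula
equidistribute to the Ricci-flat metric.
The proof bounds the number of exceptional curves, far from any
degeneration, by a count of tropical curves.
\end{abstract}
\maketitle
\tableofcontents

\noindent{\bf Notation.}
The ground field is $\C$, and $dd^c=\frac i\pi\partial\bar\partial$.
The current of integration over a curve $C$ is $[C]$. Currents carry the weak
topology. The affine cone over a projective variety $W$ is $\widehat W$.
For a polarized surface $(X,L)$ we put $d=\sqrt{L^2}$ and $A=d^2/2$.
We consider sequences with $d\to\infty$ and omit the index of the sequence.
Estimates are asserted for large $d$. Implied constants may depend
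on the sequence and on parameters which are fixed before $d$ tends to infinity.

\section{Introduction}
The correspondence theorems of Mikhalkin \cite{M}, Nishinou--Siebert
\cite{NS} and Nishinou \cite{N} answer two questions. They tell how many
holomorphic curves or discs satisfy given constraints, and they tell where
these curves are: each lies near a tropical curve.
For closed curves, the first answer remains true when the constraints move.
The second is available only near a degeneration. For discs even the first
has this limitation, as is stressed in \cite{N}.

In this paper we answer the second question away from the degeneration,
for closed curves of large degree and genus. The object which takes the
place of the tropical curve is a K\"ahler metric.

Let $\mu$ be a smooth volume form of mass one on $\PP^2$. By Yau's theorem
\cite{Y}, there is a unique K\"ahler form $\omega$ in the class of a line with
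\[
 \omega^2=\mu .
\]
Take $m=3d-1+g$ independent points with law $\mu$. The number of irreducible
curves $C$ of degree $d$ and geometric genus $g$ through them is a Gromov--Witten invariant.
We prove that \emph{if $g/(d\log d)\to\infty$, then the expected proportion of these curves
for which $[C]/d$ lies outside a given neighbourhood of $\omega$ is at most
$e^{-cm}$} (Theorem \ref{main}).

We prove the same for curves of genus $g$ through $g$ random points in the
primitive class of a K3 surface, when $g/d^{3/2}\to\infty$.
Here the holomorphic two-form gives a canonical choice of $\mu$, and $\omega$ is
then Ricci-flat. As a result, every Ricci-flat K\"ahler metric on a K3 surface
is the limit of the typical solutions of enumerative problems
(Corollary \ref{ricci}). No metric enters the statement of these problems.

The numbers of the curves in question are well understood \cite{CH,BL,G,M}.
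About their position, the closest earlier work seems to be the following.
Shiffman and Zelditch \cite{SZ} proved the equidistribution of Gaussian
random divisors. There the limit metric is put into the definition of the Gaussian
measure. Berman \cite[Section 6]{Be} conjectured a formula for the solution of the
Calabi--Yau equation, which amounts to the convergence in the mean of the single member of a
complete linear system through random points. In our setting this is the case
of maximal genus, where the problem is linear.
Kalinin, Lupercio, Serrano and Shkolnikov \cite{KLSS} obtained the real Monge--Amp\`ere
equation from an extremal tropical curve through many points.
Our subject is the nonlinear problem. The curves may have almost as many nodes as their degree
permits, their number is in general at least exponential in $m$, and there is no formula for their equations.

The proof has three steps. First, $\omega$ is characterized by lower bounds for
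its intersection numbers with small holomorphic discs.
Second, the expected number of curves which violate one of these bounds is
at most a certain weighted degree of the family of curves.
This is an algebraic number, so it can be studied after the
constraints are made to collide. This step removes the restriction to a
neighbourhood of the degeneration.
Third, we bound the weighted degree by a count of floor diagrams.
When a fraction $\sigma$ of the points collide, most diagrams spend
the same fraction of their area on them. So the curve acquires a point of
multiplicity about $\sqrt\sigma\,d$, and this square root produces the equation $\omega^2=\mu$.

We do not treat curves of small genus, in particular rational curves and
discs, nor imprimitive classes on K3 surfaces.

The paper is arranged as follows.
Section 2 fixes the setting. Section 3 contains the first two steps.
In Section 4 we estimate numbers of tropical curves.
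In Section 5 we describe the limits of curves when the constraints collide,
and in Section 6 we bound the number of curves with a given limit, by the
logarithmic deformation theory of \cite{NS,N}.
In Section 7 we prove the main theorem and give its consequences.

\section{Severi varieties and random constraints}
We consider sequences $(X,L,g)$ with $d\to\infty$ of one of the following kinds.
\begin{enumerate}
\item[(P)] $X=\PP^2$, $L=\mathcal O(d)$, $g\le\binom{d-1}2$ and $g/(d\log d)\to\infty$.
\item[(K)] $X$ is a K3 surface, $L$ is ample, $\Pic X=\Z L$, $g\le A+1$ and $g/d^{3/2}\to\infty$.
\end{enumerate}
Let $V=V_g\subset|L|$ be the closure of the set of integral curves of
geometric genus $g$. It has pure dimension
\[
 m=g-1-K_X\cdot L+\epsilon ,
\]
where $\epsilon=0$ in case (P) and $\epsilon=1$ in case (K), and its general members are
immersed (see \cite{DS}). Exactly $\deg V$ members pass through $m$ general points.
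In case (K) all members of $|L|$ are integral, so each of these curves counts once in the
invariant of Bryan and Leung, and there is no other contribution.
Their theorem \cite{BL} gives, for any $g\ge1$,
\begin{equation}\label{BL}
 \deg V_g=\text{coefficient of $q^{A+1}$ in }
 \Big(\sum_{w,\ell\ge1}w^2\ell\,q^{w\ell}\Big)^{g}\prod_{k\ge1}(1-q^k)^{-24}.
\end{equation}

Fix a compact K\"ahler surface $(X_\infty,\omega)$ with $\int\omega^2=1$.
In case (P) we take $X_\infty=\PP^2$.
In case (K) we assume that the surfaces $X$ are fibers of a smooth proper
holomorphic family, over points tending to a point with fiber $X_\infty$.
We identify the underlying smooth manifolds by a trivialization of this family.
Each $X$ is given a probability measure $\mu$ with continuous density.
We assume throughout that
\begin{equation}\label{conv}
 c_1(L)/d\longrightarrow[\omega],\qquad \mu\longrightarrow\omega^2\ \text{ uniformly}.
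\end{equation}
The currents $[C]/d$ for $C\in|L|$ then have bounded mass. Their limits as $d\to\infty$ are
closed positive $(1,1)$-currents on $X_\infty$ in the class $[\omega]$.

\begin{defn}
The \emph{random curve} is obtained by choosing $m$ independent points with law $\mu$,
and then choosing uniformly one of the $\deg V$ members of $V$ through them.
\end{defn}

\section{Intersection with holomorphic discs}
\subsection{Tests}
Put $\omega_0=\frac12dd^c|z|^2$ on $\C^2$. Then $\omega_0^2$ is the uniform
probability measure on the unit ball $B$.
\begin{defn}
A \emph{test} consists of a holomorphic chart $z=(z_1,z_2)$ of $X_\infty$
whose range contains $\overline B$, and a number $0<\sigma<\frac12$ with
$\sigma\omega_0^2<\omega^2$ on $\overline B$.
For a closed positive $(1,1)$-current $T$, put
\[
 \varphi(T)=\int_B2(1-|z|^2)\,T\wedge\omega_0 .
\]
\end{defn}
In case (K) we extend the chart holomorphically to the nearby fibers, and define $\varphi$
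there by the same formula. The function $\varphi$ is continuous under weak
convergence of positive currents, also when the fiber varies.

\begin{lem}\label{char}
Let $T$ be a closed positive $(1,1)$-current on $X_\infty$ in the class $[\omega]$.
If $\varphi(T)\ge\frac23\sqrt\sigma$ for every test, then $T=\omega$.
\end{lem}
\proof
By the Lebesgue differentiation theorem, the measure $T\wedge\omega$ has a finite density
$f(P)$ with respect to $\omega^2$ at almost every point $P$.
Take a chart $z$ centered at a Lebesgue point $P$, with $\omega=\omega_0$ at $P$.
As $r\to0$, the chart $z/r$ gives a test with $\sigma=(1-o(1))r^4$.
Since $\int_B2(1-|z|^2)\omega_0^2=\frac23$, this test has
$\varphi(T)=\frac23f(P)r^2+o(r^2)$. So $f(P)\ge1$.

Thus $T\wedge\omega\ge\omega^2$. Both sides have mass one, so they are equal.
Writing $T=\omega+dd^cv$, we see that $v$ is harmonic, hence constant. \qed\\

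Fix a test and a holomorphic frame of $L$ near $\overline B$. Put $H=H^0(X,L)$, and
\[
 \Lambda(s,\tau)=\int_B\log|s(e^\tau\xi)|\,\omega_0^2(\xi),\qquad s\in H,\ \operatorname{Re}\tau\le0 .
\]
This function is plurisubharmonic in $(s,\tau)$, continuous for $s\ne0$, and independent of
$\operatorname{Im}\tau$. In particular it is convex in $\operatorname{Re}\tau$.
If $C=\{s=0\}$, the Lelong--Jensen formula gives
\begin{equation}\label{jensen}
 \partial_\tau\Lambda(s,0)=\int_0^14r\Big(\int_{|z|<r}[C]\wedge\omega_0\Big)dr=\varphi([C]).
\end{equation}
So $\varphi([C])$ is the mean intersection number of $C$ with the discs
$\{t\xi:|t|\le1\}$, $\xi\in B$. After the origin is blown up, these are
the discs associated with a tropical half line in \cite[Subsection 2.1]{N}.

\subsection{Weighted degrees}
Give the coordinates $c_i$ of $\C^M$ positive integral weights $q_i$, and put
$\Psi=\log^+\max_i|c_i|^{1/q_i}$. For an effective algebraic cycle $Y$ of dimension $n$ in $\C^M$, put
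\[
 \wdeg Y=\int_Y(dd^c\Psi)^n .
\]
This equals $\deg(\Phi^*Y)/\prod q_i$, where $\Phi(c)=(c_i^{q_i})_i$.
We call $Y$ \emph{invariant} if it is preserved by the action $c_i\mapsto t^{q_i}c_i$ of $\C^*$.
Pulling back by $\Phi$ reduces the following properties to standard facts on the degree.
For the last one, which is the comparison theorem for Monge--Amp\`ere masses, see \cite{De}.
\begin{enumerate}
\item[(W1)] $\wdeg$ is additive, and multiplicative for products.
If all weights are $e$, then $\wdeg Y=e^{-n}\deg Y$.
\item[(W2)] Cut $Y$ by any set of linear forms in the coordinates of weight $e$.
The components of dimension $n-k$ of the intersection have total weighted degree at most
$e^k\wdeg Y$. If $Y$ is invariant and one such form cuts it properly, the intersection
cycle has weighted degree exactly $e\wdeg Y$.
\item[(W3)] The limit of $Y$ under the action, as $t\to0$, has the same weighted degree as $Y$.
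Limits of invariant cycles preserve the weighted degree.
\item[(W4)] If $\psi\ge0$ is plurisubharmonic and $\psi\le e\Psi+O(1)$, then
$\int_Y(dd^c\psi)^n\le e^n\wdeg Y$. In particular $\wdeg\pr_*Y\le\wdeg Y$ for a coordinate projection $\pr$.
\end{enumerate}

Let $R$ be a positive integer. On polynomials in $z_1,z_2$, give weight $R+w$ to the
coefficients of the monomials of degree $w$.
Choose a basis $s_i$ of $H$ whose initial forms at the center of $B$ are linearly
independent, and let $w_i$ be their degrees. Give the coefficient of $s_i$ the weight $R+w_i$.
In both cases we write $\deg_R$ for the weighted degree. The two notions agree when
$H$ is embedded in the polynomials by sending $s_i$ to its initial form.

\subsection{Comparison with the weighted degree}
The next proposition involves no limit. Its proof uses the partial Legendre transform
in the way Ross and Witt Nystr\"om \cite{RW} use it for test configurations.

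\begin{prop}\label{key}
Let $V'$ be an effective cycle of dimension $j$ in $|L|$, with cone $Y\subset H$, and let $\lambda>0$.
Choose $j$ independent uniform points of $B$. The expected number of members $C$ of $V'$
through them with $\varphi([C])<\lambda$ is at most
\[
 (R+\lambda)^{j+1}\deg_RY .
\]
\end{prop}
\proof
Put $\rho=\Lambda(\cdot,0)$. It defines a continuous metric on $\mathcal O_{|L|}(1)$, whose
curvature $dd^c\rho$ is the average over $\xi\in B$ of the hyperplanes $\{s(\xi)=0\}$.
Apply the Poincar\'e--Lelong formula and Fubini's theorem $j$ times. We find that the expectation
of the zero-cycle of members through the $j$ points is $(dd^c\rho)^j\wedge[V']$.

Let $\Omega\subset H\setminus\{0\}$ be the open cone on which $\varphi<\lambda$, and put $\rho^+=\max(\rho,0)$.
We have $\rho(cs)=\rho(s)+\log|c|$. Integrating along the lines through the origin, we see that the number in
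question is $\int_{Y\cap\Omega}(dd^c\rho^+)^{j+1}$.

By Kiselman's minimum principle \cite{Ki}, the function
\[
 \psi(s)=\max\Big(0,\ \inf_{\tau<0}\big(\Lambda(s,\tau)-\lambda\tau\big)\Big)
\]
is plurisubharmonic on $H$. For $s\in\Omega$, the function $\Lambda(s,\tau)-\lambda\tau$ is decreasing on
$\tau\le0$, by (\ref{jensen}) and convexity. So $\psi=\rho^+$ on the open set $\Omega$, and our number is at most
$\int_Y(dd^c\psi)^{j+1}$.

Let $s=\sum c_is_i$ and $r=\Psi(s)$. Then $|c_i|\le e^{(R+w_i)r}$, while
$s_i(e^{-r}\xi)=O(e^{-w_ir})$ for $\xi\in B$. So $\Lambda(s,-r)\le Rr+O(1)$, with a constant independent of $s$. Hence
$\psi\le(R+\lambda)\Psi+O(1)$, and (W4) applies. \qed

\section{Counting tropical curves}
For $x>0$ put
\[
 G(x)=\sum_{w,\ell\ge1}w^2\ell\,e^{-xw\ell},\qquad h=\log G,\qquad\theta=-h' .
\]
Thus $\theta(x)$ is the mean of $w\ell$ when $(w,\ell)$ has probability
$w^2\ell e^{-xw\ell}/G(x)$. It decreases from $\infty$ to $1$.
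Since $\sum_{w\ell\le n}w\sim\pi^2n^2/12$, we have
$(-1)^kG^{(k)}(x)\sim\frac{\pi^2}6(k+2)!\,x^{-k-3}$ as $x\to0$.
So the law of $xw\ell$ converges, with its moments, to a Gamma distribution.
As $x\to\infty$, the functions $h+x$, $\theta-1$ and $h''$ are $O(e^{-x})$.
Hence there are constants $0<c_0\le1$ and $C_0$ with
\begin{equation}\label{const}
 x\theta(x)\ge c_0,\qquad x^2h''(x)\le C_0\qquad\text{for all }x>0 .
\end{equation}

\subsection{The lower bound}
In case (P) we use the count by floor diagrams (\cite{BM}, \cite[Theorem 1.6]{FM}), which is as follows.
Take a connected graph of genus $g$ on the ordered vertices $1,\dots,d$, called floors.
Its edges are directed upward and have positive integral weights.
Attach $d$ outgoing ends of weight one, so that at each floor the outgoing weight exceeds the
incoming weight by one. A marking is a total order on the floors, edges and ends which is compatible
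with the directions and with the order of the floors. Then $\deg V$ is the sum, over isomorphism classes of marked diagrams, of
the product of the squares of the weights.

\begin{prop}\label{lower}
Suppose that $A/m$ has a limit in $[1,\infty]$, and let $\delta>0$.
There is a bounded sequence of numbers $x>0$ such that
\[
 \theta(x)\ge A/m,\qquad xA\ge c_0m,\qquad \log\deg V\ge mh(x)+xA-\delta m .
\]
\end{prop}
Note that $h(cx)=O(\log d)$ for such a sequence and any fixed $c>0$.

\proof
If the limit is $1$, take for $x$ a large constant. Then $mh(x)+xA\le\delta m$, and it suffices
to note that $\deg V\ge1$.

Otherwise define $x$ by $\theta(x)=A/m$. It converges in $[0,\infty)$, so the law of
$xw\ell$ converges, with its moments, to the law of an unbounded variable.
Restrict the sum $G(x)$ to $xw\ell\le S$. Let $G_*$ be the restricted sum and $\theta_*$ the
conditional mean of $w\ell$. For a large constant $S$ and then a small constant $\gamma>0$, we have
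\[
 \log G_*+x\theta_*\ge h(x)+x\theta(x)-\delta/2,\qquad \theta_*\le(1-5\gamma)A/m .
\]
Choose independently $g$ triples $(w,\ell,k)$ with $xw\ell\le S$ and $1\le k\le\ell$,
each with probability $w^2e^{-xw\ell}/G_*$. By Chebyshev's inequality,
$x\sum w\ell=g(x\theta_*+o(1))$ with probability tending to one.
So for any set $\mathcal E$ of outcomes whose probability tends to one,
\[
 \sum_{\mathcal E}\prod w^2\ge\exp\big(g(\log G_*+x\theta_*-o(1))\big)\ge\exp\big(mh(x)+xA-\delta m\big).
\]
Here we used $m-g=O(d)$ and $d\log d=o(m)$.
It remains to find such an $\mathcal E$ for which the left side is at most $\deg V$.
In case (K), the set $\mathcal E=\{\sum w\ell\le A\}$ will do, by (\ref{BL}).

In case (P), call the space between floors $i$ and $i+1$ the $i$-th gap.
Distribute $g$ ordered places among the gaps with $\gamma d\le i\le(1-\gamma)d$, in proportion to $i$.
The $i$-th gap receives $(1+o(1))\,gi/((1-2\gamma)A)$ places.
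Read the triple belonging to a place as an edge of weight $w$ which crosses $\ell$ consecutive
gaps, the $k$-th of which contains that place. Note that $\ell\le S/x=O(d^2/m)=o(d)$.

Let $F_i$ be the total weight crossing the $i$-th gap. It is zero for $i<\gamma d/2$.
For the other $i$, its mean is at most $\theta_*$ times the largest number of places in a gap within distance
$S/x$. This is at most $(1-2\gamma)i$.
Now $F_i$ is a sum of independent terms in $[0,S/x]$. By Chernoff's inequality, the probability that
$F_i>(1-\gamma)i$ is at most $e^{-cxd}\le e^{-c'm/d}=o(1/d)$, with constants $c,c'>0$.

So we can take for $\mathcal E$ the event that $F_i<i$ for all $i$.
For such an outcome, add an edge of weight $i-F_i$ from floor $i$ to floor $i+1$ for each $i<d$,
and put it first in its gap. Attach all the ends to floor $d$.
This gives a marked floor diagram of genus $g$, and different outcomes give different marked diagrams. \qed

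\subsection{The upper bound}
We recall the generalized Severi varieties of $(\PP^2,E)$, where $E$ is the line at infinity,
and of $(\FF_1,E)$, where $E$ is the exceptional curve.
On $\FF_1$ we only use the classes $\mathcal O(d)(-aE)$.
Such a variety is the closure of the set of reduced, possibly reducible, curves of given class and geometric genus
which do not contain $E$, and which have $\alpha_k$ branches with contact of order $k$ at assigned general points of $E$ and
$\beta_k$ such branches at unassigned points. We call $a=\sum k(\alpha_k+\beta_k)$ its \emph{width}.

The recursions of Caporaso--Harris \cite[Theorems 1.1--1.3]{CH} and Vakil \cite{V}
express its degree as a sum over the following moves. Here $e_k$ is the $k$-th unit vector.
\begin{enumerate}
\item[(M1)] If $\beta_k>0$, pass to $(\alpha+e_k,\beta-e_k)$, with coefficient $k$.
\item[(M2)] Subtract $E$ from the class and pass to $\alpha'\le\alpha$, $\beta'\ge\beta$, with coefficient
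$\binom{\alpha}{\alpha'}\binom{\beta'}{\beta}\prod_kk^{\beta'_k-\beta_k}$.
\end{enumerate}
Each move lowers the dimension by one, which determines the new genus.
The varieties of dimension zero have degree at most one.
The move (M2) lowers the width by one on $\PP^2$ and raises it by one on $\FF_1$.

On $\PP^2$ the recursion is an equality of cycles, which describes the section by the hyperplane of curves
through a general point of $E$. View a variety $W$ of width $a$ as a family of polynomials of degree at most $a$.
Its cone is invariant, since the dilations of $\C^2$ fix $E$ pointwise.
The hyperplane is given by a linear form of weight $R+a$. So (W2) gives
\begin{equation}\label{chain}
 \deg_R\widehat W=\sum_{\mathbf a}n(\mathbf a)\prod_{i=0}^r\frac1{R+a_i},\qquad r=\dim W .
\end{equation}
Here $\mathbf a=(a_0,\dots,a_r)$ with $0=a_0\le\dots\le a_r=a$. The number $n(\mathbf a)$ is the sum of the products of the
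coefficients, over the sequences of moves which have width $a_i$ in dimension $i$.

\begin{lem}\label{paths}
Fix a starting variety, a number $r=O(d^2)$ of moves, and the kind of each move.
Suppose that the width goes from $a$ to $b$, where $a,b\le2d$.
For $x>0$ bounded above, the sum of the products of the coefficients over all such sequences of moves is at most
\[
 d^{O(d)}\exp\big(rh(x)+x|a^2-b^2|/2\big).
\]
\end{lem}
\proof
We read sequences of moves as floor diagrams, in the usual way (compare \cite{BG}).
Think of $(\alpha,\beta)$ as a set of edges, with $\alpha_k$ marked and $\beta_k$ unmarked edges of weight $k$.
Multiply each degree by $\beta!=\prod\beta_k!$. This changes our sum by a factor $d^{O(d)}$.
Now (M1) chooses an unmarked edge and marks it, with a factor equal to its weight.
The move (M2) ends a subset of the marked edges and creates new unmarked edges.
Its factor is the product of the new weights divided by $(\beta'-\beta)!$.

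At most $4d$ edges are present at the start or at the finish.
Their weights, histories and factors contribute $d^{O(d)}$.
Every other edge is created, marked and ended, so it contributes the square of its weight $w$.
It is specified by the move which marks it, by $w$, and by the interval of $\ell$ consecutive widths during which
it exists. Given that move and $\ell$, there are at most $\ell$ such intervals.
Moreover $\sum w\ell$ is at most the sum $\Sigma=|a^2-b^2|/2+O(d)$ of the widths from $a$ to $b$.

Multiply each term by $e^{x(\Sigma-\sum w\ell)}\ge1$ and drop all the remaining restrictions.
The contribution of these edges is then at most $e^{x\Sigma}G(x)^{r'}$, where $r-O(d)\le r'\le r$.
Since $G(x)\ge e^{-x}$, the lemma follows. \qed\\

There are $d^{O(d)}$ ways to choose the kinds of the moves. So for varieties $W$ on $\PP^2$ and $O$ on $\FF_1$
of width $a\le2d$, and for $V_{g'}$ on a K3 surface, we have
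\begin{equation}\label{upper}
\begin{aligned}
 \log\deg W&\le h(x)\dim W+xa^2/2+O(d\log d),\\
 \log\deg O&\le h(x)\dim O+x(A-a^2/2)+O(d\log d),\\
 \log\deg V_{g'}&\le h(x)g'+xA+O(d).
\end{aligned}
\end{equation}
The last line follows from (\ref{BL}), because the coefficient of $q^n$ in $\prod(1-q^k)^{-24}$ is $e^{O(\sqrt n)}$.

\section{Pre-log curves in the degeneration}
\subsection{Collision of the constraints}\label{collision}
Fix a test with center $P_1$, and an integer $j$ with $1\le j\le3m/4$.
In case (P) put $m_0=m-j$. In case (K) fix $0<\eta<\frac18$ and a chart $z'$ centered at another point $P_2$, and put
$m_0=\lfloor\eta m\rfloor$, $j'=m-j-m_0$. Everything which refers to $P_2$ is to be omitted in case (P).

We let the constraints depend on a parameter $u$ in a small disc $\Delta$. They are
\begin{itemize}
\item $m_0$ fixed general points of $X$,
\item $j'$ points $u\xi'_i$ in the chart at $P_2$, with $\xi'_i$ general,
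\item $j$ points $u^K\xi_i$ in the chart at $P_1$, with $\xi_i$ general.
\end{itemize}
The integer $K$ is chosen after the first two groups and before the $\xi_i$, as follows.

Let $Y(u)\subset H$ be the cone over the cycle of members of $V$ through the first two groups of points.
Let $t\in\C^*$ act on $H$ by $s_i\mapsto t^{w_i}s_i$, and put
\[
 Y_0=\lim_{u\to0}\ \lim_{t\to0}\ t\cdot Y(u).
\]
By (W3), $\deg_RY_0=\deg_RY$, where $Y$ is the cone over the members of $V$ through $m-j$ general points.
The Chow form of $t\cdot Y(u)$ is, up to a factor, a polynomial in $t$ with coefficients meromorphic in $u$.
So for $K$ large,
\begin{equation}\label{Y0}
 Y_0=\lim_{u\to0}u^K\cdot Y(u).
\end{equation}

Let $\XX\to\Delta$ be the blow-up of $X\times\Delta$ along the ideals $(z_1,z_2,u^K)$ and $(z'_1,z'_2,u)$.
Its central fiber $\XX_0$ consists of the blow-up $\widetilde X$ of $X$ at $P_1,P_2$ and two planes $\Pi_1,\Pi_2$.
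They are glued along the curve $E$, which is the exceptional divisor in $\widetilde X$ and the line at infinity in each plane.
Along $E$ the family has the local equation $x_1x_2=u^K$ or $x_1x_2=u$.
The constraints converge to general points of $\widetilde X$, $\Pi_2$ and $\Pi_1$.

If an integral member of $|L|$ has multiplicities $a,a'$ at $P_1,P_2$ in case (K), then the genus formula gives
\begin{equation}\label{area}
 a(a-1)/2+a'(a'-1)/2\le A+1 .
\end{equation}
So in both cases all multiplicities are at most $2d$.

\subsection{Normal bundles}
Let $S$ be a component of $\XX_0$. Let $f:D\to S$ be a nonconstant map from a smooth connected curve of genus $g_D$, with
$f(D)\not\subset E$. Let $p_1,\dots,p_n$ be the points over $E$. Put
\[
 c_D=-\deg f^*(K_S+E),\qquad N_D=K_D\big(\textstyle\sum p_i\big)\otimes f^*\mathcal O(-K_S-E).
\]
Put $\epsilon_D=1$ if we are in case (K) and $S=\widetilde X$, and $\epsilon_D=0$ otherwise.
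If $\epsilon_D=0$, then $c_D\ge1$, with equality only for a fiber of $\widetilde X=\FF_1$.

\begin{lem}\label{normal}
Suppose that $f$ is birational onto its image. If $\epsilon_D=1$, suppose also that the image in $X$ belongs to $|L|$ and that $g_D\ge m_0$.
Then $N_D$ is globally generated, the map $H^0(N_D)\to\bigoplus_iN_D|_{p_i}$ is surjective, and its kernel has
dimension $g_D-1+c_D+\epsilon_D$.
\end{lem}
\proof
If $\epsilon_D=0$, then $\deg N_D(-\sum p_i)>2g_D-2$ and $\deg N_D\ge2g_D$, so Riemann--Roch applies.

If $\epsilon_D=1$, then $K_S=E$ and $N_D(-\sum p_i)=K_D(-2f^*E)$.
By Riemann--Roch it suffices to show that $2f^*E+p$ does not move, for any $p\in D$.
This divisor has degree at most $8d+1$.
We use the theorem of Ciliberto and Knutsen \cite[Theorem 3.1]{CK}.
It says that if $\Pic X=\Z L$ and the normalization $D$ of a member of $|L|$, with arbitrary singularities, carries a pencil of degree $k$, then
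\[
 A+1-g_D\ge l\big(g_D-(k-1)(l+1)\big),\qquad l=\Big\lfloor\frac{g_D}{2(k-1)}\Big\rfloor .
\]
For $k\le8d+1$ the right side is at least $(1-o(1))g_D^2/(32d)$.
Since $g_D\ge m_0$ and $m_0/d^{3/2}\to\infty$, this exceeds $A+1$. So there is no such pencil. \qed\\

The logarithmic normal sheaf of $f$ modulo torsion is $N_D(-\mathrm{Ram})$,
where $\mathrm{Ram}$ is the ramification divisor of $f$ outside the $p_i$. Its fiber at $p_i$ is the tangent line of $E$.
At a general member of a family of curves, the tangent space of the family injects into the space of sections of this sheaf.
The value at $p_i$ is the velocity of $f(p_i)$ along $E$ (see \cite[Lemmas 2.3 and 2.6]{CH}).
Consider a family of reduced curves $\Gamma\subset\XX_0$, the components $D$ of whose normalizations
are as in Lemma \ref{normal}. It follows that its dimension is at most
\begin{equation}\label{dim}
 \epsilon+\sum_D(g_D-1+c_D)+\sharp(\Gamma\cap E).
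\end{equation}

\subsection{The limit curves}
The following is a form of the notion of pre-log curve in \cite{NS,N}.
\begin{defn}
A stable map $f:D_0\to\XX_0$ is a \emph{simple pre-log curve} if the following hold.
\begin{enumerate}
\item[(i)] No component is contracted or mapped into $E$, and $f$ is birational onto its image.
\item[(ii)] The nodes of $D_0$ are exactly the points over $E$, and they have distinct images.
\item[(iii)] The two branches at a node lie on the two sides of $E$, and have the same order of contact with $E$.
\end{enumerate}
\end{defn}
For such a map, the bundles $N_D$ glue to a line bundle $N$ on $D_0$.

For small $u\ne0$ the constraints are in general position. After a base change $u=v^e$, the normalizations of
the $\deg V$ curves through them extend to families of stable maps to $\XX$.

\begin{prop}\label{limit}
The central member $f:D_0\to\XX_0$ of each of these families is a simple pre-log curve, unramified outside the nodes.
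No nonzero section of $N$ vanishes at all the $m$ constraints.
\end{prop}
\proof
Let $D$ run through the normalizations of the components which are neither contracted nor mapped into $E$.
Let $\Gamma$ be the union of their images. It contains the $m$ limit points.
In case (K) the image cycle in $X$ belongs to $|L|$, so it is integral.
Thus exactly one $D$ maps to $\widetilde X$, and it does so birationally.
It passes through $m_0$ general points, so $g_D\ge m_0$. Hence (\ref{dim}) applies to $\Gamma$.

Let $Z$ run through the connected components of the union of $f^{-1}(E)$, the contracted components and the nodes.
Let $b_Z\ge1$ be the number of points of $\bigsqcup D$ over $Z$. Let $p_Z$ be the arithmetic genus of $Z$
(zero for a point), and $e_Z$ the degree of $Z$ over $E$.
The relative canonical bundle of $\XX$ restricts to $K_S+E$ on $S$, and has degree $-2$ on each component of $E$.
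Since its degree and the arithmetic genus are constant in the family,
\begin{equation}\label{budget}
 m=\epsilon+\sum_D(g_D-1+c_D)+\sum_Z(b_Z-1+p_Z+2e_Z).
\end{equation}
We compare this with (\ref{dim}).

If $Z$ is not over $E$, its term is positive by stability.
If $e_Z>0$, its term exceeds $b_Z$, which bounds the number of points of $\Gamma\cap E$ coming from $Z$.
Suppose that $Z$ maps to one point of $E$. The functions $x_1,x_2$ on the total space of the family of curves
vanish on $Z$, and only on the central fiber. A nonzero principal divisor cannot be supported on $Z$, which is a point or
a negative definite curve. So $Z$ meets a branch on each side of $E$.
Its term is therefore at least one, and by stability it equals one only if $Z$ is a node.

If $D$ is a multiple cover of its image, its term exceeds that of the image, because $c_D>0$.
If two components $D$ have the same image, then the extra term is positive unless the image is a fiber of $\FF_1$.
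In that case the two components meet $E$ at the same point, and the sum over $Z$ exceeds $\sharp(\Gamma\cap E)$.

So the number (\ref{dim}) is at most $m$, and equality implies (i), (ii) and the first part of (iii).
The equation of $\XX$ along $E$ then forces the two orders of contact to agree.
Now $\Gamma$ passes through $m$ general points, and there are finitely many families to consider.
So equality holds, and $\Gamma$ is a general member of a family of dimension $m$.

By Lemma \ref{normal}, $h^0(N)=m$ and each map $H^0(N)\to H^0(N_D)$ is surjective.
The tangent space of the family is thus all of $H^0(N)$. So all sections of $N_D$ vanish on $\mathrm{Ram}$,
which must be empty. The last assertion is generic smoothness for the evaluation map at $m$ marked points. \qed\\

The parts of $\Gamma$ in $\Pi_1$ and $\Pi_2$ belong to generalized Severi varieties $W$ and $W'$ with $\alpha=0$.
Their widths $a$ and $a'$ are the multiplicities at $P_1$ and $P_2$ of the remaining part, viewed in $X$.
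That part belongs to a variety $O\subset|L|$. In case (P) we take for $O$ a generalized Severi variety of $\FF_1$ with $\alpha=0$.
In case (K) we take $O=V_{g'}$, where $g'$ is its genus.
We call $(W,W',O)$ the \emph{type} of the limit. There are $d^{O(d)}$ types.

By Proposition \ref{limit}, the number of constraints on each part lies between $\sum h^0(N_D(-\sum p_i))$ and
$\sum h^0(N_D)$, where $D$ runs through its components. Hence
\begin{equation}\label{dims}
 j\le\dim W\le j+2d,\qquad\dim W'=j'+O(d),\qquad\dim O=m_0+O(d).
\end{equation}

\section{Deformation theory}
We need only the uniqueness half of \cite[Section 7]{NS} and \cite[Section 8]{N}.
So obstructions play no role, and the target need not be toric.

\begin{lem}\label{lifts}
At most $e^{4d}$ of the families in Proposition \ref{limit} have a given central member.
\end{lem}
\proof
Give the base, $\XX$ and the family of curves the log structures defined by the central fibers.
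Near a node with order of contact $\nu$, there are coordinates on the family of curves such that
$\zeta_1\zeta_2$ is a power of $v$, $x_1=\zeta_1^\nu$ and $x_2=\zeta_2^\nu$.
The log map over the standard log point is determined by the restrictions of $\zeta_1,\zeta_2$ to the two branches.
These are $\nu$-th roots of $x_1$ and $x_2$, and $(\zeta_1,\zeta_2)$ gives the same log map as
$(c\zeta_1,c^{-1}\zeta_2)$ for $c^\nu=1$. So there are at most $\prod\nu\le e^{a+a'}\le e^{4d}$ log maps.

Suppose that two families induce the same log map and agree modulo $v^k$.
The logarithmic differential of $f$ is injective on every fiber, and its cokernel is $N$.
So the difference of the two families modulo $v^{k+1}$ is a section of $N$, as in \cite[Lemma 7.2]{NS}.
Both satisfy the constraints, so this section vanishes at the $m$ points. By Proposition \ref{limit} it is zero.
By induction the two families coincide. \qed

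\begin{prop}\label{degbound}
Let $Y$ be the cone over the members of $V$ through $m-j$ general points, and let $R=O(d)$. Then
\[
 \deg_RY\le d^{O(d)}\max\ \deg_R\widehat W\cdot\deg W'\cdot\deg O ,
\]
where the maximum is over the types which occur.
\end{prop}
\proof
Fix a type. Consider the triples $(F,F',s)\in\widehat W\times\widehat W'\times\widehat O$ satisfying the following linear conditions.
The Taylor series of $s$ at $P_1$ has no terms of degree less than $a$, and its part of degree $a$ equals that of $F$.
The same holds at $P_2$ for $a'$ and $F'$. Finally $s$ vanishes at the $m_0$ fixed points and $F'$ vanishes at the $\xi'_i$.

A limit curve of this type gives such a triple, unique up to a scalar.
The nearby triples define reduced curves with the same genera and the same number of points on $E$,
since both numbers are lower semicontinuous and are bounded above by the type.
By (\ref{dim}), without the point conditions they would form a set of dimension at most $m+1$.
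The $m-j$ points are general, so with these conditions the dimension is at most $j+1$.

Let $\mathcal M$ be the union of the components of dimension $j+1$ of the set of triples.
Since the $\xi_i$ are general, every limit curve of this type comes from $\mathcal M$.
Give weight $R+a$ to all coordinates of $F'$ and $s$. Then all our conditions have weight $R+a$.
Let $\pr(F,F',s)=F$. By (W1), (W2) and (W4),
\begin{equation}\label{bez}
 \deg_R\pr_*\mathcal M\le(R+a)^{\dim W-j}\deg_R\widehat W\cdot\deg W'\cdot\deg O .
\end{equation}

View $Y_0$ as a cycle of polynomials. By (\ref{Y0}), the rescaled equations $s(u^Kz)$ of the
$\deg V$ curves converge, up to scalars, to the zero-cycle cut on $\PP(Y_0)$ by the conditions $F(\xi_i)=0$.
The limit polynomial of a curve is the equation of its limit in $\Pi_1\setminus E$.

Let $Y_1$ be a component of $Y_0$ of multiplicity $k$. Since the $\xi_i$ are general, the zero-cycle contains a
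general point $F$ of $\PP(Y_1)$, with multiplicity at least $k$.
By Lemma \ref{lifts}, at least $e^{-4d}k$ distinct limit curves have the polynomial $F$.
As $F$ is general in $Y_1$, their number is at most the coefficient of $Y_1$ in $\sum\pr_*\mathcal M$,
where the sum is over the types. Thus $Y_0\le e^{4d}\sum\pr_*\mathcal M$.
Now use $\deg_RY=\deg_RY_0$, (\ref{bez}) and (\ref{dims}). \qed

\section{Equidistribution of curves}
\subsection{Main theorem}
\begin{thm}\label{main}
Consider a sequence of kind {\rm(P)} or {\rm(K)} satisfying {\rm(\ref{conv})}.
For every neighbourhood $U$ of $\omega$ in the space of currents there is $c>0$ such that, for large $d$,
the random curve $C$ satisfies
\[
 \Prob\big([C]/d\notin U\big)\le e^{-cm}.
\]
\end{thm}
\proof
We may assume that $U$ is open. The closed positive $(1,1)$-currents on $X_\infty$ in the class $[\omega]$
which are not in $U$ form a compact set. By Lemma \ref{char}, there are finitely many tests and $\ep>0$ such that
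each of these currents satisfies $\varphi<\frac23\sqrt\sigma-\ep$ for one of the tests.
By compactness, for large $d$ the same holds for every current $[C]/d\notin U$ with $C\in|L|$.
So it suffices to prove the following.

\begin{lem}
Fix a test and $0<\ep<\frac23\sqrt\sigma$, and put $\lambda=(\frac23\sqrt\sigma-\ep)d$.
There is $c>0$ such that $\Prob(\varphi([C])<\lambda)\le e^{-cm}$ for large $d$.
\end{lem}
\proof
It is enough to find, in any subsequence, a further subsequence for which this holds.
So we assume that $A/m$ converges in $[1,\infty]$. We first fix the constants. Put
\[
 \ep'=\frac{\ep^2}{16},\quad b=\min\Big(1,\frac{c_0\ep'}{C_0}\Big),\quad c_1=\frac{bc_0\ep'}2,
\]
\[
 \kappa=\min\Big(\frac\ep{12},\frac{c_1}2\Big),\quad c_2=\min\Big(\frac{c_1}2,\frac{\sigma\ep\kappa}{12}\Big),\quad
 R=\Big\lceil\frac d\kappa\Big\rceil .
\]
Take $x$ from Proposition \ref{lower} with $\delta=c_2/4$.
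There is a constant $C_1$ with $y\theta(y)\le C_1$ for all $0<y\le x$.
Then $xA\le C_1m$ and $h(\eta x)-h(x)\le C_1\log(1/\eta)$. In case (K) we take $\eta$ so small that
\begin{equation}\label{eta}
 m_0\big(h(\eta x)-h(x)\big)+\eta xA\le\delta m .
\end{equation}

For large $d$ we can write $\mu=\sigma\omega_0^2|_B+(1-\sigma)\mu'$, with $\mu'$ an absolutely continuous probability measure.
So the constraints consist of a binomially distributed number $j$ of uniform points of $B$, and $m-j$ points with law $\mu'$.
Outside an event whose probability is exponentially small in $m$, we have
\[
 \sigma/2\le j/m\le3/4,\qquad \tfrac23\sqrt{j/m}\ge\tfrac23\sqrt\sigma-\ep/4 .
\]
Condition on such a $j$ and on the other $m-j$ points, which are almost surely general.
Apply Propositions \ref{key} and \ref{degbound} and formula (\ref{chain}), which has $d^{O(d)}$ terms.
The conditional probability that $\varphi([C])<\lambda$ is at most
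\[
 d^{O(d)}\max Q_1Q_2,\qquad
 Q_1=\frac{n(\mathbf a)\deg W'\deg O}{\deg V},\quad Q_2=\prod_{i=0}^j\frac{R+\lambda}{R+a_i},
\]
where the maximum is over the types and the sequences $\mathbf a$.

We estimate $Q_1$. Let $0\le i\le j$ and $x\le x_1\le2x$.
Apply Lemma \ref{paths} with the parameter $x_1$ to the last $i$ moves, and with $x$ to the others. By (\ref{dims}),
\[
 \log n(\mathbf a)\le ih(x_1)+x_1a_i^2/2+(j-i)h(x)+x(a^2-a_i^2)/2+o(m).
\]
We also have
\[
 \log(\deg W'\deg O)\le(m-j)h(x)+x(A-a^2/2)+\delta m+o(m).
\]
In case (P) this is the second line of (\ref{upper}). In case (K), use the first line for $W'$ and the third line,
with the parameter $\eta x$, for $O$. Then apply (\ref{area}) and (\ref{eta}).
Together with Proposition \ref{lower}, we obtain
\begin{equation}\label{Q1}
 \log Q_1\le i\big(h(x_1)-h(x)\big)+(x_1-x)a_i^2/2+2\delta m+o(m).
\end{equation}
There are two cases.

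Suppose first that $a_i<(\sqrt{i/m}-\ep/4)d$ for some $i\le j$.
Then $a_i^2/2\le(i/m-\ep')A\le i\theta(x)-\ep'A$. Take $x_1=(1+b)x$. By (\ref{const}),
$h(x_1)-h(x)\le-bx\theta(x)+C_0b^2/2$. So the first two terms on the right of (\ref{Q1}) add up to at most
\[
 -b\ep'xA+C_0b^2m/2\le-c_1m .
\]
On the other hand, $\log Q_2\le(j+1)\lambda/R\le\kappa m\le c_1m/2$.

Suppose next that $a_i\ge(\sqrt{i/m}-\ep/4)d$ for all $i\le j$.
Then the mean of $a_0,\dots,a_j$ is at least $\lambda+\ep d/3$. Since $a_i\le2d$,
\[
 \log Q_2\le\sum_{i=0}^j\Big(\frac{\lambda-a_i}R+\frac{a_i^2}{2R^2}\Big)
 \le(j+1)\Big(-\frac{\ep\kappa}3+2\kappa^2+o(1)\Big)\le-c_2m+o(m).
\]
Here we use (\ref{Q1}) with $x_1=x$.

In both cases $\log(Q_1Q_2)\le-c_2m/2+o(m)$, uniformly in $j$, the type and $\mathbf a$.
Since $d\log d=o(m)$, this proves the lemma and the theorem. \qed

\begin{cor}\label{as}
Suppose that $d$ is strictly increasing. Almost surely, for every neighbourhood $U$ of $\omega$ there is $c>0$ such that for large $d$,
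all but at most $e^{-cm}\deg V$ of the curves through the random points satisfy $[C]/d\in U$. In particular, almost surely,
\[
 \frac1{d\deg V}\sum_C[C]\longrightarrow\omega .
\]
\end{cor}
\proof
Our currents lie in a compact metrizable set, so countably many $U$ suffice.
Apply Markov's inequality and the Borel--Cantelli lemma. \qed

\begin{rem}
The order $m$ of the exponent is optimal. Let $\omega'\ne\omega$ be a K\"ahler form in the same class.
Then $\omega'^2\le C\mu$ for a constant $C$. By the theorem for $\omega'$, the random curve for $\mu$ is near $\omega'$
with probability at least $\frac12C^{-m}$.
\end{rem}

\subsection{Examples}
\subsubsection{The plane.}
Any smooth volume form $\mu$ of mass one on $\PP^2$ is $\omega^2$ for a unique K\"ahler form $\omega$ \cite{Y}.
So Corollary \ref{as} expresses the solution of this Monge--Amp\`ere equation as a limit of averages of nodal curves.
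One may take, for example, $g=\lfloor d\log^2d\rfloor$. The curves then have $(1-o(1))d^2/2$ nodes.

\subsubsection{Ricci-flat metrics.}
A K3 surface with holomorphic two-form $\Omega_X$ has the canonical probability measure
$\mu_X=\Omega_X\wedge\overline\Omega_X/\int\Omega_X\wedge\overline\Omega_X$.

\begin{cor}\label{ricci}
Let $\omega$ be a Ricci-flat K\"ahler form with $\int\omega^2=1$ on a K3 surface $X_\infty$, projective or not.
There are polarized K3 surfaces $(X,L)$ with $\Pic X=\Z L$ such that $X\to X_\infty$, $d\to\infty$ and $c_1(L)/d\to[\omega]$.
For any such sequence and any $g\le A+1$ with $g/d^{3/2}\to\infty$,
the curves of genus $g$ in $|L|$ through $g$ independent points with law $\mu_X$
equidistribute to $\omega$ in the sense of Theorem \ref{main}.
\end{cor}
\proof
Choose primitive classes $l\in H^2(X_\infty,\Z)$ with $l^2\to\infty$ and $l/\sqrt{l^2}\to[\omega]$.
The period of $X_\infty$ is orthogonal to $[\omega]$. So it is a limit of very general periods orthogonal to $l$.
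By the local Torelli theorem, these are the periods of fibers $X$ of the Kuranishi family, and $\Pic X=\Z l$.
The class $l$ has positive square and is positive on a K\"ahler class, so it is ample.
Since $\omega$ is Ricci-flat, $\mu_X\to\mu_{X_\infty}=\omega^2$. Thus (\ref{conv}) holds. \qed

\subsection{A variant for a fixed K3 surface}
Let $L$ be a primitive ample class on an arbitrary K3 surface $X$.
Then $(X,L)$ is a limit of pairs $(X',L')$ with $\Pic X'=\Z L'$.
Let $V$ now be a limit of the cycles $V_g\subset|L'|$. It is an effective cycle in $|L|$ whose degree is the
Bryan--Leung invariant. Define the random curve by counting the members of $V$ with their multiplicities.

\begin{prop}
With this definition, Theorem \ref{main} holds in case {\rm(K)} for primitive ample $L$, without the assumption $\Pic X=\Z L$.
\end{prop}
\proof
We may assume that $U$ is closed. Fix $d$. For almost all constraints, the zero-cycles of curves on $X'$ converge to the zero-cycle on $X$.
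By Fatou's lemma, we can choose $X'$ arbitrarily near $X$ so that the probability of $[C]/d\notin U$ on $X$
exceeds that on $X'$ by at most $e^{-m}$. Apply Theorem \ref{main} to the sequence of these $X'$. \qed\\

In particular, let $X$ be a fixed projective K3 surface of Picard number at least two.
Every ray of its ample cone is a limit of rays spanned by primitive ample classes with $d\to\infty$.
So the Ricci-flat metric in any real ample class is a limit of curves on $X$ itself.

\end{document}
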